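\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\exn}{{\bf E}}
\newcommand{\pr}{{\bf P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{{\bf 1}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Wc}{\mathcal{W}}

\newtheorem{theo}{Theorem}
\newtheorem{lemo}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{rema}{Remark}

\title{The optimal rate of Gaussian approximation for multicolor P\'olya urns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider P\'olya urns that start with $N$ balls of arbitrarily many colors and run for $n$ steps. We approximate the cumulative color counts by a Gaussian field, uniformly in time, in the number of colors and in the initial composition, with an error of order $(n/N)\ln N+\ln^{3/2}n$. We also prove that no coupling achieves a smaller order, whatever the relation between $n$ and $N$. This sharpens a theorem of Borovkov, in which the approximating field was not Gaussian and the second term was $\ln^2n$. The main step in the lower bound is to show that the sequential uniform empirical process cannot be coupled with a Kiefer process with an error below $c\ln^{3/2}n$. Combined with an upper bound of Castelle, this determines the optimal rate in the Koml\'os--Major--Tusn\'ady approximation by a Kiefer process.
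\end{abstract}

\section{Introduction and main results}

A simple model of tissue growth~\cite{BiLaSi08,BiLa09} starts with $N$ cells arranged in a row. At each step, a uniformly chosen cell is replaced by two adjacent daughter cells. Let $M_N(k,n)$, $0\le k\le N$, be the number of cells that descend from the first $k$ initial cells after $n$ steps. This is the current position of a marker originally attached to the $k$th cell. In the biological application both $N$ and $n$ are large, and one would like to replace $M_N$ by a Gaussian field.

If markers are placed at $0=N_0<N_1<\cdots<N_{d+1}=N$, then the gaps
\[
M_N(N_j,n)-M_N(N_{j-1},n),\qquad j=1,\ldots,d+1,
\]
are the color counts in the classical P\'olya urn started with $N_j-N_{j-1}$ balls of color~$j$. The field $M_N$ thus contains all the urns with $N$ initial balls. A bound that is uniform in $k$ is uniform in the number of colors and in the initial composition.

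For a fixed initial composition, the color proportions converge to a Dirichlet vector~\cite{BlMa73}; for convergence rates, see~\cite{GoRe13,Ja19}. The case of large $N$ was studied by Borovkov~\cite{Bo19}. Let $W^0$ be a Brownian bridge and $K$ an independent Kiefer process, that is, a continuous centered Gaussian field on $[0,1]\times\R_+$ with covariance $(y\wedge y'-yy')(t\wedge t')$. Theorem~1 of~\cite{Bo19} gives a construction in which, a.s.\ and uniformly in $y=k/N$,
\begin{multline}\label{old}
M_N(k,n)=(N+n)y+\frac{n}{N^{1/2}}W^0(y)
+K\Bigl(y+\frac{W^0(y)}{N^{1/2}}+O\Bigl(\frac{\ln N}N\Bigr),\,n\Bigr)\\
+O\Bigl(\frac nN\ln N+\ln^2n\Bigr).
\end{multline}
Functional central limit theorems were deduced from this in~\cite{Bo19}, and Dean~\cite{De22} extended them to balanced replacement rules.

The approximation in~\eqref{old} is not Gaussian, since the first argument of $K$ is random. Deleting the random shift creates an error of order $n^{1/2}N^{-1/4}$. For the closely related sequential quantile process, Deheuvels~\cite{De97} showed that a loss of this kind occurs in every approximation by a Kiefer process. We will see that for the urn it can be avoided altogether.

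The term $\ln^2n$ in~\eqref{old} comes from the theorem of Koml\'os, Major and Tusn\'ady~\cite{KMT} on approximating the sequential empirical process
\[
\phi(y,m):=\sum_{l=1}^m\bigl(\ind(U_l\le y)-y\bigr),\qquad y\in[0,1],\quad m\ge0,
\]
by a Kiefer process (see also~\cite{CaLB98}). Here $U_1,U_2,\ldots$ are independent and uniform on $(0,1)$. The lower bound given by~\cite{KMT} has order $\ln n$. Castelle~\cite{Ca09} reduced the upper bound to $\ln^{3/2}n$ and conjectured that this is optimal. We know of no earlier lower bound of order larger than $\ln n$; see~\cite{HLWP26} for recent lower bounds in related problems.

In this paper we find the exact order of the best approximation of $M_N$ by the Gaussian field
\[
G_N(k,n):=(N+n)\frac kN+\frac n{N^{1/2}}W^0\Bigl(\frac kN\Bigr)+K\Bigl(\frac kN,n\Bigr),
\]
where the independent processes $W^0$ and $K$ may be chosen differently for different $N$. Put
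\[
\Delta_N(n):=\max_{0\le k\le N}\max_{0\le m\le n}|M_N(k,m)-G_N(k,m)|,
\qquad
r(N,n):=\frac nN\ln N+\ln^{3/2}n.
\]
The letters $c$ and $C$ denote positive absolute constants whose values may change between occurrences.

\begin{theo}\label{T1}
The fields $M_N$ and $G_N$, $N\ge2$, can be constructed on one probability space with random variables $\eta,\eta_2,\eta_3,\ldots\ge0$, each exceeding $x\ge 0$ with probability at most $e^{-x}$, so that for all $N,n\ge2$
\begin{equation}\label{main}
\Delta_N(n)\le C\Bigl(\frac nN+\sqrt{\frac nN}\,\Bigr)(\ln N+\eta_N)+C(\ln n)^{1/2}(\ln n+\eta).
\end{equation}
In particular, $\limsup_{N\wedge n\to\infty}\Delta_N(n)/r(N,n)\le C$ a.s.
\end{theo}

The optimality of this bound rests on the next result, which confirms Castelle's conjecture for the Kiefer process. We call a random field $\Gamma$ \emph{symmetric} if $\Gamma$ and $-\Gamma$ have the same law.

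\begin{theo}\label{T2}
For all sufficiently large $n$ and any Kiefer process $K$ defined on the same probability space as $\phi$,
\begin{equation}\label{kiefer}
\pr\Bigl(\max_{m\le n}\sup_{y\in[0,1]}|\phi(y,m)-K(y,m)|\le c\ln^{3/2}n\Bigr)\le n^{-1/5}.
\end{equation}
If $K$ is replaced by any symmetric field that is c\`adl\`ag in $y$, the probability is at most $1/2+n^{-1/5}$.
\end{theo}

By monotonicity and the Borel--Cantelli lemma along powers of two, the maximum in~\eqref{kiefer} a.s.\ exceeds $c\ln^{3/2}n$ for all large $n$.

\begin{theo}\label{T3}
Uniformly over all couplings of $M_N$ and $G_N$,
\[
\pr\bigl(\Delta_N(n)\le c\,r(N,n)\bigr)\to0\quad\mbox{as}\quad N\wedge n\to\infty.
\]
If $G_N$ is replaced by $\exn M_N$ plus any symmetric field, this probability is at most $1/2+o(1)$.
\end{theo}

\begin{coro}\label{C1}
For all $N,n\ge2$,
\[
c\,r(N,n)\le\inf\exn\Delta_N(n)\le C\,r(N,n),
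\]
where the infimum is over all couplings of $M_N$ and $G_N$.
\end{coro}

The fluctuations of $M_N$ have order $(n(N+n)/N)^{1/2}$, which is much larger than $r(N,n)$ whenever $N\wedge n\to\infty$. So Theorem~\ref{T1} provides rates in all three regimes $n\ll N$, $n\asymp N$ and $n\gg N$ of Corollary~1 in~\cite{Bo19}. The two terms of $r(N,n)$ exchange dominance at $n\asymp N(\ln N)^{1/2}$. By the second part of Theorem~\ref{T3}, no other Gaussian field with the correct mean gives a better order.

To prove Theorem~\ref{T1}, we start from the mixture representation used in~\cite{Bo19} and remove the random shift by an isometry of the underlying white noise. To prove Theorem~\ref{T2}, we construct an odd functional whose gradient is, up to a small error, bounded in $L^1$. It detects the skewness of $\phi$ on about $\ln^2n$ pairs of scales, each contributing about $(\ln n)^{-1/2}$. Its gradient is modeled on the Riesz products of discrepancy theory~\cite{Ha81}, modified so as to preserve marginal densities. Skewness was used in~\cite{HLWP26} to obtain a mean-square lower bound, of order one in our scaling. The exponent $3/2$ also appears in Wei's recent solution~\cite{We26} of Tusn\'ady's discrepancy problem in the plane, which we do not use.

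\begin{rema}\rm
Our lower bounds concern the simultaneous approximation of all the markers, which is the uniformity asserted in~\eqref{old}. We make no claim of optimality for a fixed number of colors.
\end{rema}

\section{Proofs}

We write $\|\cdot\|$ for the $L^2$ or Euclidean norm and $|\cdot|$ for the length or area of a set.

\begin{proof}[Proof of Theorem~\ref{T1}]
A dyadic interval $J=[j2^h,(j+1)2^h)$ is the \emph{parent} of its left and right halves $J_-$ and $J_+$. The intervals $[0,1),[1,2),[2,4),\ldots$ are called \emph{blocks}. For a family of dyadic intervals with at most four members of each length, summing geometric series gives
\begin{equation}\label{schur}
\Bigl\|\sum_Ja_J|J|^{-1/2}\ind_J\Bigr\|^2
\le2\sum_{|J|\le|J'|}|a_Ja_{J'}|\Bigl(\frac{|J|}{|J'|}\Bigr)^{1/2}\le C\sum_Ja_J^2 .
\end{equation}

The first lemma replaces a random clock by a deterministic one. It is a Gaussian version of the dyadic scheme of~\cite{KMT}; for related couplings, see~\cite{Ca02}.

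\begin{lemo}\label{L1}
Let $T$ be a random nondecreasing function on $\R_+$ with $T(0)=0$. Suppose that $X_i:=T(i)-T(i-1)-1$ satisfy
\begin{equation}\label{mgf}
\exn\exp\sum_if_iX_i\le\exp\sum_if_i^2
\end{equation}
for all finitely supported sequences with $\max|f_i|\le1/2$. Then there is a linear isometry $\Uc:L^2(\R_+)\to L^2(\R)$, depending measurably on $T$, such that $D(t):=\ind_{[0,T(t))}-\Uc\ind_{[0,t)}$ satisfies
\[
\pr(\|D(t)\|^2>C\ell)\le e^{-\ell},\qquad t\ge0,\quad\ell\ge\ln(t+3).
\]
\end{lemo}

\begin{proof}[Proof of Lemma~\ref{L1}]
For $J=[u,u')$ put $J^T:=[T(u),T(u'))$, $T(J):=|J^T|$, $D(J):=D(u')-D(u)$ and $\delta_J:=|J|^{-1/2}\bigl|T(J)-|J|\bigr|$. Consider the Haar basis of $L^2(\R_+)$ formed by $|J|^{-1/2}\ind_J$, where $J$ is a block, and $|J|^{-1/2}(\ind_{J_-}-\ind_{J_+})$, where $J$ is a dyadic subinterval of a block. Let $\Uc$ map these functions, respectively, to
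\[
e_J:=\frac{\ind_{J^T}}{T(J)^{1/2}},\qquad
h_J:=\tau_J\Bigl(\frac{\ind_{J_-^T}}{T(J_-)}-\frac{\ind_{J_+^T}}{T(J_+)}\Bigr),\quad
\tau_J^2:=\frac{T(J_-)T(J_+)}{T(J)}.
\]
When a denominator vanishes, use instead a vector reserved for that basis function in a fixed orthonormal system in $L^2(-\infty,0)$. The images are orthonormal, so $\Uc$ is an isometry. With the convention $0/0=0$, direct calculation gives
\begin{align}
D(J)&=(T(J)^{1/2}-|J|^{1/2})e_J\quad\mbox{for blocks }J,\label{top}\\
D(J_-)-\tfrac12D(J)&=a_J\ind_{J^T}+(\tau_J-\tfrac12|J|^{1/2})h_J,\qquad a_J:=\frac{T(J_-)-T(J_+)}{2T(J)}.\label{mid}
\end{align}
The coefficient in~\eqref{top} is at most $\delta_J$ in modulus. For $\epsilon_J:=\delta_{J_-}+\delta_{J_+}$ we have
\begin{equation}\label{coef}
|\tau_J-\tfrac12|J|^{1/2}|\le2\epsilon_J,\qquad
|a_J|T(J)\le\epsilon_J|J|^{1/2},\qquad|a_J|\le\epsilon_J|J|^{-1/2}.
\end{equation}
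The first bound holds because $xy/(x+y)$ is $1$-Lipschitz in each variable. The second is immediate, and it gives the third when $T(J)\ge|J|/2$. Otherwise $\epsilon_J|J|^{-1/2}\ge1/2\ge|a_J|$.

Let $\lambda$ be the power of two in $[\ell,2\ell)$, and $t':=\lambda\lfloor t/\lambda\rfloor$. Let $\Jc$ consist of the dyadic intervals with $\lambda\le|J|\le t\vee\lambda$ whose parent contains $0$ or $t$. The norms of $D(\lambda)$ and $D(t)-D(t')$ are at most $2\lambda^{1/2}+\delta_J$, with $J=[0,\lambda)$ and $J=[t',t'+\lambda)$, respectively.

If $t'>0$, successive linear interpolation expresses $D(t')-D(\lambda)$ as a combination, with coefficients in $[0,1]$, of the vectors~\eqref{top} with $J\in\Jc$ and the vectors~\eqref{mid} with $J\ni t$ and $J_\pm\in\Jc$. The terms containing $e_J$ and $h_J$ are orthogonal. By~\eqref{coef} and~\eqref{schur}, the sum of the remaining terms has squared norm at most
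\[
2\sum_{J\subseteq J'}|a_J|T(J)|a_{J'}|\le2\sum_{J\subseteq J'}\epsilon_J\epsilon_{J'}(|J|/|J'|)^{1/2}\le C\sum_{J\in\Jc}\delta_J^2 .
\]
Hence $\|D(t)\|^2\le C\lambda+C\sum_{J\in\Jc}\delta_J^2$.

For a unit vector $(b_J)\in\R^{\Jc}$, write $\sum b_J|J|^{-1/2}(T(J)-|J|)=\sum f_iX_i$. Then $\sum f_i^2\le C$ by~\eqref{schur}, and $\max|f_i|\le C\lambda^{-1/2}$. Applying~\eqref{mgf} to $c\lambda^{1/2}f$, we see that this sum exceeds $u\lambda^{1/2}$ with probability at most $e^{(C-cu)\lambda}$. Since $\Jc$ has at most $C\ell$ members, the unit sphere of $\R^\Jc$ has a $\frac12$-net with at most $e^{C\ell}$ points. A union bound with a large constant $u$ gives $\pr(\sum\delta_J^2>C\ell)\le e^{-\ell}$. Lemma~\ref{L1} is proved.
\end{proof}

The rate in the next lemma, and the idea of obtaining it from martingale cancellation, are due to Castelle~\cite{Ca09}. We include a short proof of the form we need. Below, $\ell$ can be replaced by a constant multiple of itself at the expense of changing $C$, and this absorbs union bounds over $e^{C\ell}$ events.

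\begin{lemo}\label{L2}
There is a coupling of $\phi$ with a Kiefer process $K$ such that, for all $n\ge2$ and $\ell\ge3\ln n$,
\[
\pr\Bigl(\max_{m\le n}\sup_y|\phi(y,m)-K(y,m)|>C\ell(\ln n)^{1/2}\Bigr)\le e^{-\ell}.
\]
\end{lemo}

\begin{proof}[Proof of Lemma~\ref{L2}]
We first couple a simple symmetric random walk $S$ with a Brownian motion $B$ so that
\begin{equation}\label{walk}
\exn e^{u(S(k)-B(k))}\le e^{Cu^2\ln(k+1)},\qquad k=0,1,\ldots,\quad|u|\le c.
\end{equation}
Write $S(J)$ and $B(J)$ for increments. We use Theorems~3.1 and~3.2 of~\cite{Ch12}. The first couples $S(J)$ with an $N(0,|J|)$ variable so that their difference $\varepsilon$ satisfies $\exn e^{c|\varepsilon|}\le C$. The second couples $S(J_-)-S(J)/2$, conditionally on $S(J)$, with an $N(0,|J|/4)$ variable so that
\[
\exn\bigl(e^{u|\varepsilon|}\mid S(J)\bigr)\le C\exp(Cu^2S(J)^2/|J|),\qquad0\le u\le c
\]
(for $|J|=2$ this is trivial). As $\varepsilon$ is conditionally centered, it follows that
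\[
\exn\bigl(e^{u\varepsilon}\mid S(J)\bigr)\le\exp(Cu^2\sigma_J^2),\qquad|u|\le c,\quad\sigma_J^2:=1+S(J)^2/|J|.
\]
Indeed, for $|u|\le c/\sigma_J$ one uses Taylor's formula, and for larger $|u|$ the prefactor is absorbed in the exponent.

Use the first coupling for the blocks and the second for their successive bisections, taking the normal variables as $B(J)$ and $B(J_-)-B(J)/2$. These normal variables are independent, so they define $B$ at the integers; fill in the rest with Brownian bridges. Then $S(k)-B(k)$ is a sum of at most $C\ln(k+1)$ of the errors $\varepsilon$, with weights in $[0,1]$, the bisected intervals being those that contain $k$. Successive conditioning and the Cauchy--Schwarz inequality give
\[
\exn e^{u(S(k)-B(k))}\le e^{Cu^2\ln(k+1)}\Bigl(\exn\exp\Bigl(Cu^2\sum_J\frac{S(J)^2}{|J|}\Bigr)\Bigr)^{1/2},
\]
where the sum is over these bisected intervals. With independent standard normal $g_J$, the last expectation equals $\exn\exp(C'u\sum g_JS(J)|J|^{-1/2})$ for a constant $C'$. By~\eqref{schur} and $\cosh x\le e^{x^2/2}$, it is at most $\exn\exp(Cu^2\sum g_J^2)$. This proves~\eqref{walk}.

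For the dyadic intervals $I\subseteq[0,1)$, take independent copies $(S_I,B_I)$ of this pair, and extend each $B_I$ independently to a two-sided Brownian motion. Define $U_1,U_2,\ldots$ digit by digit: the $j$th point to fall in $I$ goes to $I_-$ if the $j$th step of $S_I$ is $+1$, and to $I_+$ otherwise. The $U_l$ are independent and uniform. The clock
\[
T_I(s):=\#\{l\le s/|I|:U_l\in I\}
\]
has independent binomial increments of mean one over unit intervals, so it satisfies~\eqref{mgf}. Let $\Uc_I$ and $D_I$ be given by Lemma~\ref{L1}, and put $B_I'(s):=\int\Uc_I\ind_{[0,s)}\,dB_I$.

Let $\Fc_i$ be generated by the pairs with $|I|>2^{-i}$. For $|I|=2^{-i}$, the clocks $T_I$ are $\Fc_i$-measurable. Given $\Fc_i$, the corresponding $B_I'$ are therefore independent Brownian motions, and they are $\Fc_{i+1}$-measurable. So all the $B_I'$ are independent. If $\Lambda_I$ denotes the tent function of height $1/2$ over $I$, then
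\[
K(y,t):=\sum_I\Lambda_I(y)B_I'(|I|t)
\]
is a Kiefer process, by L\'evy's construction of the Brownian bridge.

Let $h:=\lceil\log_2n\rceil$, $y\in2^{-h}\mathbb Z\cap[0,1)$ and $m\le n$. Since $\phi(y,m)=\sum_I\Lambda_I(y)S_I(T_I(|I|m))$, we have
\[
\phi(y,m)-K(y,m)=\sum_I\Lambda_I(y)(S_I-B_I)(T_I(|I|m))+\sum_I\Lambda_I(y)\int D_I(|I|m)\,dB_I ,
\]
where $I$ runs over the $h$ intervals with $y\in I$ and $|I|>2^{-h}$. By~\eqref{walk} and successive conditioning, the first sum has moment generating function at most $e^{Cu^2\ln^2n}$ for $|u|\le c$. Taking $|u|=c(\ln n)^{-1/2}$ bounds this sum by $C\ell(\ln n)^{1/2}$, outside an event of probability $e^{-\ell}$.

The terms of the second sum are conditionally centered normal, with predictable variances. By Lemma~\ref{L1}, all these variances are at most $C\ell$ outside an event of probability $e^{-\ell}$. After discarding the terms with larger variance, the sum has moment generating function at most $e^{Cu^2\ell\ln n}$. So it obeys the same bound as the first sum.

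Now take a union bound over $y$ and $m$. Outside another event of probability $e^{-\ell}$, no dyadic interval of length $2^{-h}$ contains more than $C\ell$ of the points $U_1,\ldots,U_n$, and no $K(\cdot,m)$, $m\le n$, oscillates by more than $C\ell^{1/2}$ on such an interval. This extends the bound to all $y$. Lemma~\ref{L2} is proved.
\end{proof}

We return to the theorem and fix the coupling $(\phi,K)$ of Lemma~\ref{L2}. Taking $\ell=3\ln n+x$ and summing over $n$, we obtain a variable $\eta$ with $\pr(\eta>x)\le e^{-x}$ such that
\begin{equation}\label{e1}
\max_{m\le n}\sup_y|\phi(y,m)-K(y,m)|\le C(\ln n)^{1/2}(\ln n+\eta),\qquad n\ge2.
\end{equation}

For each $N$, independently of $(\phi,K)$, take independent standard exponential variables $Y_1,\ldots,Y_N$, with partial sums $\widehat Y_k$. By~\cite{KMT}, they can be coupled with a Brownian motion $B$ so that
\[
\pr\Bigl(\max_{k\le N}|\widehat Y_k-k-B(k)|>C\ell\Bigr)\le e^{-\ell},\qquad\ell\ge3\ln N.
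\]
Put $V_k:=\widehat Y_k/\widehat Y_N$ and $W^0(y):=N^{-1/2}(B(Ny)-yB(N))$. By the Blackwell--MacQueen theorem~\cite{BlMa73}, we may set
\begin{equation}\label{mix}
M_N(k,m):=k+\#\{l\le m:U_l\le V_k\}=k+mV_k+\phi(V_k,m).
\end{equation}

Let $T(s):=NV_{\lfloor s\rfloor}$ for $s\le N$, and $T(s):=s$ for $s>N$. Since $\widehat Y_N$ is independent of $(V_k)$, we have $X_i=\exn(Y_i-1\mid V_1,\ldots,V_N)$ for $i\le N$. Thus~\eqref{mgf} follows from Jensen's inequality and the bound $e^{-f}/(1-f)\le e^{f^2}$, $|f|\le1/2$. Chernoff's bound shows that, outside an event of probability $e^{-\ell}$,
\begin{equation}\label{dkw}
\max_k|NV_k-k|\le N\wedge C(N\ell)^{1/2},\qquad|\widehat Y_N-N|\le C((N\ell)^{1/2}+\ell).
\end{equation}
The identity $NV_k-k=\widehat Y_k-(k/N)\widehat Y_N+(NV_k-k)(1-\widehat Y_N/N)$ now gives, again outside an event of probability $e^{-\ell}$,
\begin{equation}\label{e2}
\max_k|V_k-k/N-N^{-1/2}W^0(k/N)|\le C\ell/N.
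\end{equation}

It remains to straighten $K(V_k,m)$. By adding independent Gaussian components to $K$, construct a white noise $\Wc$ on $\R\times\R_+$, independent of $(Y_i)$ and $B$, such that
\[
K(y,t)=N^{-1/2}\Wc_t(\ind_{[0,Ny)}-y\ind_{[0,N)}),\qquad\Wc_t(f):=\Wc(f\otimes\ind_{[0,t]}).
\]
With $\Uc$ and $D$ given by Lemma~\ref{L1} for the present clock $T$, define
\[
K_N(y,t):=N^{-1/2}\Wc_t\bigl(\Uc(\ind_{[0,Ny)}-y\ind_{[0,N)})\bigr).
\]
Conditionally on $(Y_i)$ and $B$, this is a Kiefer process. Hence it is a Kiefer process independent of $W^0$, and we define $G_N$ using $W^0$ and $K_N$. As $T(N)=N$,
\begin{gather*}
K(V_k,m)-K_N(k/N,m)=N^{-1/2}\Wc_m(f_k),\\
f_k:=D(k)-(k/N)D(N)-(V_k-k/N)\ind_{[0,N)}.
\end{gather*}
By Lemma~\ref{L1} and~\eqref{dkw}, $\max_k\|f_k\|^2\le C\ell$ outside an event of probability $e^{-\ell}$. Conditionally, $\Wc_m(f_k)$ is $N(0,m\|f_k\|^2)$. So, outside an event of probability $e^{-\ell}$, for all $k\le N$ and $m\ge1$,
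\begin{equation}\label{e3}
|K(V_k,m)-K_N(k/N,m)|\le C\sqrt{\frac{m\ell(\ell+\ln m)}N}\le C\Bigl(\ell\sqrt{\frac mN}+\frac{m\ell}N+\ln m\Bigr).
\end{equation}

Substituting \eqref{e1}, \eqref{e2} and~\eqref{e3} in~\eqref{mix}, with $\ell=3\ln N+x$, proves~\eqref{main}. Finally,
\begin{equation}\label{elem}
(n/N)^{1/2}\ln N\le C\ln n,\qquad2\le n\le N,
\end{equation}
and a.s.\ $\eta_N\le2\ln N$ for all large $N$. This gives the last assertion of Theorem~\ref{T1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $\psi$ be the function on $[0,1]$ with slopes $\pm1$ whose graph consists of five consecutive triangles, of signed heights $-1,-1,2,-1,-1$ times $1/12$. Put $\rho:=\psi'$. Then
\[
\int\rho=\int\psi=\int x\psi(x)\,dx=0,\qquad\int\psi^3>0.
\]
Fix a multiple $\beta$ of $12$ so large that $\int\chi^3\ge\frac12\int\psi^3$ whenever $\sup|\chi-\psi|\le1/\beta$.

For a $\beta$-adic interval $I\subseteq[0,1)$, let $\rho_I$ be $\rho$ transplanted affinely to $I$ and extended by zero. Let $\psi_I(x):=\int_0^x\rho_I$. The $\rho_I$ are orthogonal. So are the $\psi_I$, because $\psi_I$ is linear on each smaller $\beta$-adic interval. For a $\beta$-adic rectangle $R=I\times J$, put
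\[
\rho_R:=\rho_I\otimes\rho_J,\qquad\psi_R:=\psi_I\otimes\psi_J,\qquad v_R:=\psi_R/\|\psi_R\|.
\]
Then $\|\psi_R\|=|R|^{3/2}\int\psi^2$, the $v_R$ are orthonormal, and $|v_R|\le C|R|^{-1/2}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{kappa}
\kappa(R_1,R_2,R_3):=\iint v_{R_1}v_{R_2}v_{R_3}
\quad\mbox{satisfies}\quad|\kappa|\le C\min_i|R_i|^{-1/2}.
\end{equation}

Given a finite family $\Rc$ of such rectangles, assign to a bounded function $X$ on the unit square the coordinates $z_R(X):=\|\psi_R\|^{-1}\iint X\rho_R$, $R\in\Rc$. Let $Z$ be a standard normal vector in $\R^\Rc$. For a smooth function $F$ on $\R^\Rc$, define
\[
\Dc F(z):=\sum_R\partial_RF(z)\frac{\rho_R}{\|\psi_R\|},\qquad
\Tc F:=\sum_{R_1,R_2,R_3}\kappa(R_1,R_2,R_3)\,\exn\,\partial_{R_1}\partial_{R_2}\partial_{R_3}F(Z).
\]
The derivative of $X\mapsto F(z(X))$ in a direction $e$ equals $\iint e\,\Dc F$. Thus $\|\Dc F\|_1$ controls the sensitivity of $F$ to uniformly small perturbations. The number $\Tc F$ will measure its sensitivity to skewness.

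\begin{lemo}\label{L3}
For every sufficiently large integer $L$, there are a family $\Rc$ of $\beta$-adic rectangles with sides at least $\beta^{-40L}$ and an odd smooth function $F$ on $\R^\Rc$ such that
\[
\exn\|\Dc F(Z)\|_1\le2,\qquad\Tc F\ge cL^{3/2},
\]
and $F$ and its partial derivatives of order at most six are bounded by $e^{CL}(1+\|z\|)$.
\end{lemo}

\begin{proof}[Proof of Lemma~\ref{L3}]
Put $k:=\lceil\ln L\rceil$, $A:=\lfloor L/k\rfloor$ and $\theta:=(8L)^{-1/2}$. We first treat $k\times k$ pairs of scales, and then combine $A^2$ well-separated groups of this kind.

\smallskip
\emph{Step 1: one group of scales.}
Let $\Ic$ be the set of $\beta$-adic intervals $I\subseteq[0,1)$ with $|I|>\beta^{-k}$, and $\Rc_0:=\{I\times J:I,J\in\Ic\}$. Note that $\Rc_0$ has at most $\beta^{2k}$ members. Let $\Pc$ be the set of strictly positive functions of the form $p=1+\sum_{I\in\Ic}c_I\rho_I$. These are probability densities. For $p\in\Pc$ and $I\in\Ic$, put
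\[
p(I):=\int_Ip,\qquad\gamma_I:=\frac1{p(I)}\int p\rho_I,\qquad\omega_I:=1-\gamma_I^2,\qquad h_I:=\rho_I-\gamma_I\ind_I .
\]
On $I$ we have $p=|I|^{-1}p(I)(1+\gamma_I\rho_I)+\sum_{I'\subsetneq I}c_{I'}\rho_{I'}$. Since $\rho_I^2=\ind_I$ and $h_I$ is constant on each $I'\subsetneq I$, this gives
\begin{equation}\label{ph}
ph_I=|I|^{-1}\omega_Ip(I)\rho_I+\sum_{I'\subsetneq I}c'_{I'}\rho_{I'}
\end{equation}
for some coefficients $c'_{I'}$. We record three consequences.

(a) The $h_I$ are centered and orthogonal in $L^2(p)$, with squared norms $\omega_Ip(I)$.

(b) The primitive of $ph_I$ vanishes off $I$. On $I$ it is $\omega_Ip(I)$ times the transplant of a function $\chi$ with $\sup|\chi-\psi|\le1/\beta$. Indeed, by~\eqref{ph}, $\chi$ agrees with $\psi$ at the multiples of $1/\beta$, and it is monotone between them.

(c) Let $H(p):=\int p\ln p$. Under $p$, the $\beta$ children of $I$ have conditional probabilities $(1+\gamma_I\rho_I)/\beta$. The chain rule for entropy and Pinsker's inequality give $H(p)\ge\frac12\sum_Ip(I)\gamma_I^2$. Hence
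\[
k-2H(p)\le\sum_{I\in\Ic}\omega_Ip(I)\le k.
\]

For $\nu=\sum_{R\in\Rc_0}c_R\rho_R$, let $\widehat\nu:=\sum c_R\psi_R$ be its double primitive, and define the linear form $\langle\nu,z\rangle:=\sum c_R\|\psi_R\|z_R$ on $\R^{\Rc_0}$. Then $\Dc\langle\nu,\cdot\rangle=\nu$, the variable $\langle\nu,Z\rangle$ is $N(0,\|\widehat\nu\|^2)$, and
\begin{equation}\label{ridge}
\Tc g(\langle\nu,\cdot\rangle)=\exn g'''(\langle\nu,Z\rangle)\iint\widehat\nu^{\,3}
\end{equation}
for smooth $g$ with bounded third derivative.

Let $p,q\in\Pc$. For $R=I\times J\in\Rc_0$, put $\nu_R:=ph_I\otimes qh_J$ and $\sigma_R:=\|\widehat\nu_R\|\in(0,1]$. Here the quantities indexed by $I$ are built from $p$, and those indexed by $J$ from $q$. Define
\[
\Phi_{p,q}(z):=\langle(p-1)\otimes(q-1),z\rangle-\theta\sum_{R\in\Rc_0}\sigma_R\sin\frac{\langle\nu_R,z\rangle}{\sigma_R}.
\]
The coefficients of any $\nu$ satisfy $|c_R|\le\|\nu\|_1/|R|$, so
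\begin{equation}\label{size}
|\Phi_{p,q}(z)|\le C\beta^{2k}\bigl(1+\max_R|z_R|\bigr).
\end{equation}
By~\eqref{ridge}, (b) and (c),
\begin{align}
\Tc\Phi_{p,q}&=\theta e^{-1/2}\sum_R\sigma_R^{-2}\iint\widehat\nu_R^{\,3}
\ge c\theta\sum_I\omega_Ip(I)\sum_J\omega_Jq(J)\notag\\
&\ge c\theta k\bigl(k-2H(p)-2H(q)\bigr).\label{gain}
\end{align}
In the last step we used $xy\ge k(x+y-k)$ for $x,y\le k$.

Next, define a function on the unit square by
\begin{equation}\label{pi}
\pi:=p\otimes1+1\otimes q-1+\Dc\Phi_{p,q}(z)=(p\otimes q)(1-\theta f),
\end{equation}
where $f:=\sum_{R=I\times J}\cos(\langle\nu_R,z\rangle/\sigma_R)\,h_I\otimes h_J$. Each point lies in $k^2$ rectangles of $\Rc_0$, so $\theta|f|\le4\theta k^2\le1/2$ for large $L$. By (a), $\pi$ is a positive density with marginals $p$ and $q$. By~\eqref{ph}, its conditional densities $\pi(\cdot,y)/q(y)$ and $\pi(x,\cdot)/p(x)$ belong to $\Pc$. Using $\ln(1+u)\le u$ and (a) again, we get
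\begin{equation}\label{info}
\iint\pi\ln\frac{\pi}{p\otimes q}\le\theta^2\iint f^2\,p\otimes q\le\theta^2k^2 .
\end{equation}

\emph{Step 2: combining the groups.}
A \emph{cell of type} $(a,b)$ is a $\beta$-adic rectangle with sides $\beta^{-40ka}$ and $\beta^{-40kb}$. For each cell $Q$ with $0\le a,b<A$, let $\Rc_Q$ be the image of $\Rc_0$ under the natural affine map of the unit square onto $Q$. Let $\Rc$ be the (disjoint) union of these families. For $z\in\R^\Rc$, we regard $z_Q:=(z_R:R\in\Rc_Q)$ as a vector in $\R^{\Rc_0}$.

Given $z$, we define probability densities $\mu_{a,b}$, $0\le a,b\le A$, each constant on the cells of type $(a,b)$. Start with $\mu_{a,0}=\mu_{0,b}=1$. Suppose that on each cell $Q$ of type $(a,b)$, $a,b<A$, in the coordinates $(x,y)\in[0,1)^2$ of that cell,
\[
\mu_{a,b}=\frac{w_Q}{|Q|},\qquad\mu_{a+1,b}=\frac{w_Q}{|Q|}p_Q(x),\qquad\mu_{a,b+1}=\frac{w_Q}{|Q|}q_Q(y),
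\]
with $w_Q>0$ and $p_Q,q_Q\in\Pc$. Then we set
\[
\mu_{a+1,b+1}:=\frac{w_Q}{|Q|}\pi_Q(x,y)\quad\mbox{on }Q,
\]
where $\pi_Q$ is the density~\eqref{pi} built from $p_Q$, $q_Q$ and $z_Q$.

The supposition is preserved by the recursion. If $b=0$, then $p_Q=1$. If $b\ge1$ and $Q'\supset Q$ has type $(a,b-1)$, then $p_Q$ is the conditional density $\pi_{Q'}(\cdot,y)/q_{Q'}(y)$, which is the same for all $y$ corresponding to $Q$. The argument for $q_Q$ is symmetric. By induction, $w_Q$, $p_Q$ and $q_Q$ depend only on the vectors $z_{Q'}$ with $Q'\supsetneq Q$. The masses $w_Q$ of the cells of any one type add up to one.

For $Q'$ of type $(a,b-1)$, summation over the cells $Q\subset Q'$ of type $(a,b)$ gives
\[
\sum_Qw_QH(p_Q)=w_{Q'}\Bigl(H(p_{Q'})+\iint\pi_{Q'}\ln\frac{\pi_{Q'}}{p_{Q'}\otimes q_{Q'}}\Bigr).
\]
By~\eqref{info} and induction on $b$, the sum of $w_QH(p_Q)$ over all cells of one type is at most $A\theta^2k^2\le k/8$. The same holds for $q_Q$. Summing~\eqref{gain} over the $A^2$ types, we find that for every $z$
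\begin{equation}\label{total}
\sum_Qw_Q\,\Tc\Phi_{p_Q,q_Q}\ge c\theta A^2k^2/2\ge cL^{3/2}.
\end{equation}
Here and below, sums over $Q$ run over all cells with $a,b<A$.

Put $F_Q(z):=w_Q|Q|^{1/2}\Phi_{p_Q,q_Q}(z_Q)$, and let $\Dc_Q$ be the part of $\Dc$ involving $R\in\Rc_Q$. Transplanting rectangles to $Q$ multiplies $\|\psi_R\|$ by $|Q|^{3/2}$ and $\kappa$ by $|Q|^{-1/2}$. So, by~\eqref{pi},
\[
\Dc_QF_Q=(\mu_{a+1,b+1}-\mu_{a+1,b}-\mu_{a,b+1}+\mu_{a,b})\ind_Q .
\]
These terms telescope, and therefore for every $z$
\begin{equation}\label{tele}
\Bigl\|\sum_Q\Dc_QF_Q\Bigr\|_1=\|\mu_{A,A}-1\|_1\le2 .
\end{equation}

\emph{Step 3: smoothing.}
It remains to control the dependence of $F_Q$ on the larger cells. Let $Z'$ be an independent copy of $Z$, and put
\[
\overline F_Q(z):=\exn F_Q\bigl((z+Z')/\sqrt2\bigr),\qquad\overline F:=\sum_Q\overline F_Q,\qquad\widetilde Z:=(Z+Z')/\sqrt2 .
\]
Differentiating the Gaussian density gives, for every multi-index $\alpha$,
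\begin{equation}\label{herm}
\partial^\alpha\overline F_Q(z)=\exn\bigl[F_Q\bigl((z+Z')/\sqrt2\bigr){\rm He}_\alpha(Z')\bigr],
\end{equation}
where ${\rm He}_\alpha$ is the corresponding product of Hermite polynomials. Since $w_Q\le1$ and $\Rc$ has at most $e^{CL}$ members, \eqref{size} and~\eqref{herm} yield the required bounds on the derivatives of $\overline F$.

The variable $Z^*:=1+\max_R(|Z_R|\vee|Z_R'|)$ satisfies $\exn(Z^*)^4\le CL^2$. As the masses of each type add up to one, \eqref{size} gives
\begin{equation}\label{sumF}
\sum_Q|Q|^{-1/2}|F_Q(\widetilde Z)|\le CA^2\beta^{2k}Z^* .
\end{equation}
Call $R$ \emph{outer} for $Q$ if $R\in\Rc_{Q'}$ for some cell $Q'\supsetneq Q$. In that case $|R|\ge\beta^{-2k}|Q'|\ge\beta^{38k}|Q|$, so
\[
|R|^{-1/2}\le\beta^{-19k}|Q|^{-1/2}.
\]
The function $\overline F_Q$ depends on at most $A^2\beta^{2k}$ coordinates, each either outer or in $\Rc_Q$. Also, $\|\rho_R\|_1/\|\psi_R\|\le C|R|^{-1/2}$. By~\eqref{herm} and~\eqref{sumF}, the derivatives of the $\overline F_Q$ in outer coordinates contribute to $\exn\|\Dc\overline F(Z)\|_1$ at most
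\[
C(A^2\beta^{2k})\,\beta^{-19k}\,A^2\beta^{2k}\,\exn(Z^*)^2\le CL^5\beta^{-15k}.
\]
Using~\eqref{kappa} as well, we see that the terms of $\sum_Q\Tc\overline F_Q$ with at least one outer index have total modulus at most
\[
C(A^2\beta^{2k})^3\,\beta^{-19k}\,A^2\beta^{2k}\,\exn(Z^*)^4\le CL^{10}\beta^{-11k}.
\]
Both bounds are $O(1/L)$, because $\beta^k\ge L$.

In the remaining terms we differentiate $F_Q$ in $z_Q$ under the expectation. Their contribution to $\Dc\overline F(Z)$ is $2^{-1/2}\exn(\sum_Q\Dc_QF_Q(\widetilde Z)\mid Z)$, whose $L^1$ norm is at most $\sqrt2$ by~\eqref{tele}. The vector $\widetilde Z_Q$ is standard normal and independent of $(w_Q,p_Q,q_Q)$ evaluated at $\widetilde Z$. So their contribution to $\Tc\overline F$ is $2^{-3/2}\exn\sum_Qw_Q\Tc\Phi_{p_Q,q_Q}$, which is at least $cL^{3/2}$ by~\eqref{total}.

Thus $\overline F$ has all the required properties except oddness. Its odd part $F(z):=(\overline F(z)-\overline F(-z))/2$ retains them, since $Z$ is symmetric. Lemma~\ref{L3} is proved.
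\end{proof}

We now average $F$ over many short time intervals. Let
\[
m:=\lfloor n^{1/4}\rfloor,\qquad n_0:=\lfloor n/m\rfloor\ge m^3,\qquad L:=\lfloor\epsilon\ln m\rfloor .
\]
The absolute constant $\epsilon>0$ is chosen so small that each of the finitely many factors $e^{CL}$ below is at most $m^{1/4}$. For a field $\Gamma$ and $0\le j<n_0$, let $z^j(\Gamma)$ be the coordinate vector of the function $(y,t)\mapsto m^{-1/2}\Gamma(y,jm+\lfloor mt\rfloor)$. Define the odd functional
\[
\Theta(\Gamma):=\frac{m^{1/2}}{n_0}\sum_{j<n_0}F(z^j(\Gamma)).
\]
Write $v:=(v_R)_{R\in\Rc}$. Since $\int\rho_J=\int\psi_I=0$, integration gives
\[
z^j(\phi)=m^{-1/2}\sum_{l=1}^mv(U_{jm+l},l/m).
\]
The summands are independent, centered and bounded by $e^{CL}$. The vectors $z^j(\phi)$ are i.i.d., and so are the $z^j(K)$. The latter are sums of the same form, with Gaussian summands having the same covariances. In particular, $\exn F(z^0(K))=0$.

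Replace the summands of $z^0(K)$ by those of $z^0(\phi)$ one at a time, as in Lindeberg's method. Let $\zeta_l$ be the hybrid sum at the $l$th replacement, with the $l$th summand omitted. All these sums have moments of order up to six bounded by $e^{CL}$. Taylor's formula with a fourth-order remainder gives
\begin{equation}\label{lind}
\exn F(z^0(\phi))=\frac1{6m^{3/2}}\sum_{l=1}^m\exn\,F'''(\zeta_l)\bigl[v(U_l,l/m)^{\otimes3}\bigr]+O(e^{CL}/m),
\end{equation}
where $U_l$ is independent of $\zeta_l$.

The $v_R$ are orthonormal and $e^{CL}$-Lipschitz. So the covariance matrices of $\zeta_l$ and $z^0(\phi)$ differ from the identity by $O(e^{CL}/m)$. The same replacement argument with a third-order remainder, followed by Gaussian interpolation between the covariances, shows that
\begin{equation}\label{clt}
\exn g(\zeta)=\exn g(Z)+O(e^{CL}m^{-1/2}),\qquad\zeta=\zeta_l\mbox{ or }z^0(\phi),
\end{equation}
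whenever $g$ and its derivatives of order at most three are bounded by $e^{CL}(1+\|z\|)^3$. Apply~\eqref{clt} to the third derivatives of $F$ in~\eqref{lind}, and replace the Riemann sum over $l$ by an integral. This gives
\[
\exn\Theta(\phi)=\tfrac16\Tc F+O(e^{CL}m^{-1/2}).
\]
Applying~\eqref{clt} to $g(z):=\iint(1+(\Dc F(z))^2)^{1/2}$ gives $\exn\|\Dc F(z^0(\phi))\|_1\le4$ for large $n$.

The variances of $\Theta(\phi)$ and $\Theta(K)$ are at most $me^{CL}/n_0$. By Chebyshev's inequality, there is an absolute constant $c_1>0$ such that $|\Theta(K)|\le1$ and
\begin{equation}\label{good}
\Theta(\phi)\ge2c_1L^{3/2},\qquad
\frac1{n_0}\sum_j\|\Dc F(z^j(\phi))\|_1\le5,\qquad
\frac1{n_0}\sum_j\|z^j(\phi)\|\le e^{CL},
\end{equation}
outside an event of probability $O(1/m)$.

Suppose that~\eqref{good} holds and that $|\Gamma-\phi|\le\delta:=c_1L^{3/2}/10$ up to time $n$. Then $\|z^j(\Gamma)-z^j(\phi)\|\le e^{CL}m^{-1/2}$, and Taylor's formula gives
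\[
|\Theta(\Gamma)-\Theta(\phi)|\le5\delta+O(e^{CL}m^{-1/2}).
\]
Hence $\Theta(\Gamma)>1$ for large $n$. This event has probability $O(1/m)$ when $\Gamma=K$. It has probability at most $1/2$ when $\Gamma$ is symmetric, because $\Theta$ is odd. Since $L\asymp\ln n$, Theorem~\ref{T2} is proved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Recall that $\exn M_N(k,m)=(N+m)k/N$. By~\eqref{elem},
\[
r(N,n)\le C\max\Bigl\{\ln^{3/2}(N\wedge n),\ \ind(n\ge N)\frac nN\ln N\Bigr\}.
\]
It suffices to prove the theorem for each of these two terms, and then to use the larger one for each pair $(N,n)$.

Let $n':=n\wedge\lfloor N^{1/3}\rfloor$. At step $l$, with probability at least $1-l/N$, the index of the initial ancestor of the dividing cell can be matched with an independent uniform index. We can therefore enlarge the probability space so that it carries independent uniform $U_l$ with the following property. Outside an event of probability $O(N^{-1/3})$, the numbers $\lceil NU_l\rceil$, $l\le n'$, are distinct and equal to these ancestor indices. Then the field
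\[
\Gamma(y,m):=(G_N-\exn M_N)(\lfloor Ny\rfloor,m)
\]
is within $\Delta_N(n)+2$ of $\phi(y,m)$ for all $y$ and $m\le n'$. For the original $G_N$, we have $\max_{m\le n'}\sup_y|\Gamma-K|\to0$ in probability, by the modulus of continuity of $K$ and because $n'N^{-1/2}\to0$. In the second part of the theorem, $\Gamma$ is symmetric. In both cases Theorem~\ref{T2} applies and gives the first term, as $\ln n'\asymp\ln(N\wedge n)$.

Now let $n\ge N$. For a function $x$ on $\{0,\ldots,N\}$, let $\Psi(x)$ be the sum of the largest and the smallest of its increments $x(k)-x(k-1)$. This functional is odd and $4$-Lipschitz in the uniform norm.

By~\eqref{mix}, given $(Y_i)$, the $k$th increment of $M_N(\cdot,n)$ is one plus a binomial variable with parameters $n$ and $Y_k/\widehat Y_N$. With probability tending to one, $\max_kY_k/\widehat Y_N\ge(\ln N)/(2N)$, and so the largest increment is at least $(n/3N)\ln N$. All the increments are positive and have mean $1+n/N\le2n/N$. Hence, with probability tending to one,
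\[
\Psi\bigl((M_N-\exn M_N)(\cdot,n)\bigr)\ge\frac n{4N}\ln N .
\]
The increments of $(G_N-\exn M_N)(\cdot,n)$ are centered normal with variances at most $2n^2/N^2$, so for this function $\Psi=O_P((n/N)(\ln N)^{1/2})$. For any symmetric field, $\Psi\le0$ with probability at least $1/2$. This gives the second term, and Theorem~\ref{T3} is proved.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
The upper bound follows from~\eqref{main} and~\eqref{elem}. By Theorem~\ref{T3}, the lower bound holds when $N\wedge n$ exceeds an absolute constant $C_0$.

If $n\le C_0$, then $r(N,n)\le C$. The variable $M_N(\lfloor N/2\rfloor,1)$ is integer-valued, whereas $G_N(\lfloor N/2\rfloor,1)$ is normal with variance between $2/9$ and $1$. So $\exn\Delta_N(n)\ge c$.

If $N\le C_0$, then $r(N,n)\le Cn$. We have $M_N(1,n)\ge0$, whereas $G_N(1,n)$ is normal with mean at most $2n$ and standard deviation at least $cn$. So $\exn\Delta_N(n)\ge cn$. The corollary is proved.
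\end{proof}

\begin{thebibliography}{99}

\bibitem{BiLa09}
{\sc Binder, B.J., and Landman, K.A.} (2009).
Exclusion processes on a growing domain.
{\em J.~Theoret.\ Biol.} 259, 541--551.

\bibitem{BiLaSi08}
{\sc Binder, B.J., Landman, K.A., and Simpson, M.J.} (2008).
Modeling proliferative tissue growth: A general approach and an avian case study.
{\em Phys.\ Rev.\ E} 78, 031912.

\bibitem{BlMa73}
{\sc Blackwell, D., and MacQueen, J.B.} (1973).
Ferguson distributions via P\'olya urn schemes.
{\em Ann.\ Statist.} 1, 353--355.

\bibitem{Bo19}
{\sc Borovkov, K.} (2019).
Gaussian process approximations for multicolor P\'olya urn models.
arXiv:1912.09665.

\bibitem{Ca02}
{\sc Castelle, N.} (2002).
Approximations fortes pour des processus bivari\'es.
{\em Canad.\ J.\ Math.} 54, 533--553.

\bibitem{Ca09}
{\sc Castelle, N.} (2009).
Improvement of two Hungarian bivariate theorems.
arXiv:0906.3952.

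\bibitem{CaLB98}
{\sc Castelle, N., and Laurent-Bonvalot, F.} (1998).
Strong approximations of bivariate uniform empirical processes.
{\em Ann.\ Inst.\ H.~Poincar\'e Probab.\ Statist.} 34, 425--480.

\bibitem{Ch12}
{\sc Chatterjee, S.} (2012).
A new approach to strong embeddings.
{\em Probab.\ Theory Related Fields} 152, 231--264.

\bibitem{De22}
{\sc Dean, C.B.C.} (2022).
Functional limit theorems for P\'olya urns with growing initial compositions.
arXiv:2206.05138.

\bibitem{De97}
{\sc Deheuvels, P.} (1997).
Strong laws for local quantile processes.
{\em Ann.\ Probab.} 25, 2007--2054.

\bibitem{GoRe13}
{\sc Goldstein, L., and Reinert, G.} (2013).
Stein's method for the Beta distribution and the P\'olya--Eggenberger urn.
{\em J.~Appl.\ Probab.} 50, 1187--1205.

\bibitem{Ha81}
{\sc Hal\'asz, G.} (1981).
On Roth's method in the theory of irregularities of point distributions.
In: {\em Recent Progress in Analytic Number Theory,} Vol.~2. Academic Press, London, 79--94.

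\bibitem{HLWP26}
{\sc Huang, L., Lin, J., Wang, T., and Pang, L.} (2026).
The positivity barrier in empirical-to-Gaussian approximation.
arXiv:2612.19842.

\bibitem{Ja19}
{\sc Janson, S.} (2019).
Rate of convergence for traditional P\'olya urns.
arXiv:1911.09569.

\bibitem{KMT}
{\sc Koml\'os, J., Major, P., and Tusn\'ady, G.} (1975, 1976).
An approximation of partial sums of independent RV's, and the sample DF. I, II.
{\em Z.~Wahrscheinlichkeitstheor.\ verw.\ Geb.} 32, 111--131; 34, 33--58.

\bibitem{We26}
{\sc Wei, Z.} (2026).
Tight bounds for Tusn\'ady's problem in the plane.
arXiv:2610.08130.

\end{thebibliography}
\end{document}
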